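\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\CC}{\mathcal C}
\newcommand{\CI}{\mathcal I}
\newcommand{\CV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{A H\"ormander theorem for singular stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of H\"ormander's theorem for systems of singular stochastic PDEs whose noise acts only along some directions of the target space. If the noise vector fields generate all directions under a bracket determined by the leading part of the nonlinearity, then the law of the solution at positive times depends continuously, in total variation, on the initial condition. This holds for generalised KPZ systems, $\Phi^p_d$ systems and equations of Yang--Mills type, in every dimension and arbitrarily close to criticality. The bracket condition is necessary for homogeneous $\Phi^p_d$ systems and for analytic geometric stochastic heat equations without drift.

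Together with the support theorem, this gives uniqueness of the invariant measure for hypoelliptic equations such as a chain of $\Phi^4_3$ fields forced at one end. The proof uses neither Norris's lemma nor an adjoint equation. Its main step is a deterministic theorem which turns higher order controllability at polynomial cost into the strong Feller property.
\end{abstract}

\tableofcontents

\section{Introduction}

This article extends H\"ormander's theorem, in the form used in ergodic theory, to singular stochastic PDEs. In finite dimensions that form is the following. Consider
\[
dX=V_0(X)\,dt+\sum_{i\ge1}V_i(X)\circ dW_i
\]
with finitely many smooth vector fields on $\R^n$. If the Lie algebra generated by $(V_i)_{i\ge 1}$ spans $\R^n$ at every point, then the law of $X_t$ is continuous in total variation as a function of $X_0$ \cite{Hor,Mal}. In particular $X$ is strong Feller. The theorem of Stroock and Varadhan \cite{SV} identifies the support of the same law. The two results together are the usual way of showing that a degenerate diffusion has at most one invariant measure.

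For singular stochastic PDEs, Hairer and Sch\"onbauer \cite{HS} proved a general support theorem which allows degenerate noise. The strong Feller property was obtained by Hairer and Mattingly \cite{HM18}, but only in the elliptic case, where the noise acts in every direction. We replace ellipticity by a bracket condition.

We consider systems
\begin{equation}\label{e:main}
\partial_tu=\Delta u+F(u,\nabla u)+\sum_{i=1}^{n_0}\sigma_i(u)\,\xi_i,\qquad u\colon\R_+\times\T^d\to\R^n .
\end{equation}
The noises are $\xi_i=\mathcal K*\tilde\xi_i$, where the $\tilde\xi_i$ are independent space-time white noises and $\mathcal K$ is a distribution supported in the ball of radius $1/4$. We assume that, for some $\beta'\ge\beta\ge0$,
\begin{equation}\label{e:noise}
\langle k\rangle^{-\beta'}\lesssim|\hat{\mathcal K}(k)|\lesssim\langle k\rangle^{-\beta},\qquad \langle k\rangle=1+|k_0|^{1/2}+|k_1|+\dots+|k_d| .
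\end{equation}
White noise is the case $\beta=\beta'=0$. The linear equation then has regularity just below $\alpha=\beta+1-d/2$. We treat three types of equation.
\begin{itemize}
\item In \emph{type I}, $0<\alpha<1$ and
\[
F=\sum_{\mu,\nu}\Gamma^{\mu\nu}(u)(\partial_\mu u,\partial_\nu u)+\sum_\mu B^\mu(u)\partial_\mu u+B^0(u).
\]
The $\sigma_i$ and all coefficients are smooth, and the bilinear maps are normalised by $\Gamma^{\mu\nu}(V,W)=\Gamma^{\nu\mu}(W,V)$. We set $a=0$.
\item In \emph{types II and III}, the $\sigma_i$ are constant and
\[
F=P(u)+\sum_\mu Q^\mu(u)\partial_\mu u ,
\]
where $P$ and the $Q^\mu$ are polynomials of degrees at most $p\ge2$ and $q\ge0$. We set $a=\min\{2/(p-1),1/q\}$ and assume $-a<\alpha\le0$. The equation is of type II if $p>2q+1$ and of type III otherwise.
\end{itemize}
In each case $\alpha>-a$ is the subcriticality condition. By a solution we mean the BPHZ solution of \cite{Hai,BHZ,BCCH}. It has the form $u=S+v$, where $S=S(\xi)$ is an explicit stationary distribution, which vanishes in type I. The remainder $v$ starts from a given $x\in\CC^\eta(\T^d)$, with $\eta>0$ small, and exists up to an explosion time $T_*\in(0,\infty]$.

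To see what a bracket should be, consider the example
\begin{equation}\label{e:example}
\partial_tu_1=\partial_x^2u_1+\xi,\qquad\partial_tu_2=\partial_x^2u_2+(\partial_xu_1)^2
\end{equation}
from \cite{HS}. A rapidly oscillating shift of $\xi$ barely changes $u_1$, but it acts on the second equation like a change of the renormalisation constant. As a result, the solution has full support. This suggests that counterterms play the role of Lie brackets. It does not by itself say anything about null sets: there are infinitely many unforced modes, the shift produces the desired effect only approximately, and its Cameron--Martin norm diverges as the error tends to zero.

\subsection{The main theorem}

We define the \emph{brackets} of vector fields $V_1,V_2,\dots$ on $\R^n$ to be
\begin{equation}\label{e:brackets}
\begin{aligned}
&\nabla_{V_1}V_2=DV_2\,V_1+\tfrac1d\textstyle\sum_\mu\Gamma^{\mu\mu}(V_1,V_2)&&\text{in type I},\\
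&D^pP(V_1,\dots,V_p)&&\text{in type II},\\
&D^qQ^\mu(V_2,V_3,\dots,V_{q+1})V_1-D^qQ^\mu(V_1,V_3,\dots,V_{q+1})V_2,\quad \mu\le d,&&\text{in type III}.
\end{aligned}
\end{equation}
Let $\CV$ be the smallest linear space of vector fields which contains the $\sigma_i$ and is closed under brackets. In type I it contains the Lie algebra generated by the $\sigma_i$, because $[V,W]=\nabla_VW-\nabla_WV$. In types II and III it consists of constant vectors.

\begin{assumption}\label{a:H}
For every $u\in\R^n$ one has $\{V(u):V\in\CV\}=\R^n$.
\end{assumption}

For $t>0$, let $\mathbf P^t_x$ be the law of the pair $(T_*,u|_{(t,T_*)})$, with the event $T_*\le t$ sent to a cemetery state.

\begin{theorem}\label{t:main}
Under Assumption~\ref{a:H}, the map $x\mapsto\mathbf P_x^t$ is continuous in total variation for every $t>0$.
\end{theorem}

No a priori bound is assumed, and the solution need not be a Markov process. When the noise is white, the generalised KPZ equation in $d=1$ and the $P(\Phi)_2$ and $\Phi^4_3$ systems define Markov processes on H\"older--Besov spaces. The same proof shows that their transition probabilities are continuous in total variation, so that they are strong Feller.

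Assumption~\ref{a:H} involves only the $\sigma_i$ and the leading part of $F$. For the two families of examples in \cite{HS}, no weaker condition on these data can suffice.

\begin{theorem}\label{t:sharp}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The equation is of type II, $Q=0$, and $P$ is homogeneous of degree $p$.
\item[(b)] The equation is of type I with $d=1$ and white noise, $\Gamma$ and the $\sigma_i$ are real analytic, $B^0=B^1=0$, and $u$ is a geometric solution in the sense of \cite{BGHZ}.
\end{enumerate}
Then the conclusion of Theorem~\ref{t:main} holds if and only if Assumption~\ref{a:H} does.
\end{theorem}

\begin{remark}
Geometric solutions are BPHZ solutions for a different $B^0$, so Theorem~\ref{t:main} applies to them. We do not use brackets with the lower order terms of $F$. For a particular equation in which such terms are present, Assumption~\ref{a:H} is therefore sufficient but need not be necessary.
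\end{remark}

We now compare this with earlier work. For singular equations with nondegenerate noise, the strong Feller property was proved in \cite{HM18,TW}. Densities for finite-dimensional projections were obtained in \cite{CFG,GL,Sch}, and \cite{GL} allows a degenerate covariance in the scalar $\Phi^4_3$ equation. For non-singular equations, Eckmann and Hairer \cite{EH} proved the strong Feller property with finitely many unforced modes. Liu and Xiang \cite{LX} recently proved it for a one-dimensional heat equation driven by a single Brownian motion. The infinite-dimensional H\"ormander theorems of \cite{HM06,HM11,GH} concern finite-dimensional noise, and give the asymptotic strong Feller property or densities of projections. We know of no earlier strong Feller theorem for a singular system with unforced components.

Several of our tools have a history. Producing counterterms by oscillating shifts is the idea behind the support theorems \cite{CF,HS}, and the use of stationary non-Gaussian shifts controlled by a BPHZ theorem comes from \cite{HS}. Iterating such a construction is the saturation method of control theory \cite{AS,GHM}. Regularised least squares controls appear in \cite{HM06}, and are combined with a change of variables in \cite{KNS}. Controlling on a sequence of shrinking time intervals is familiar from \cite{LR}. The main new ingredient is the reduction of order in Proposition~\ref{p:reduce}.

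\subsection{Applications}

In the next two corollaries the noise is white, and the state space is the closure of the smooth functions in $\CC^\eta$, with $\eta\in(-\frac23,-\frac12)$ for $\Phi^4_3$. We call the process \emph{regular} if the restrictions to the state space of its transition probabilities, for all initial conditions and all positive times, are mutually equivalent and have full support. A regular strong Feller process has at most one invariant probability measure. If it has one, then it never explodes and converges to that measure in total variation from every initial condition; see Appendix~\ref{s:ergodic}.

\subsubsection{Systems of $\Phi^4_3$ equations}

\begin{corollary}\label{c:phi}
Let $d=3$, $p=3$ and $Q=0$. Under Assumption~\ref{a:H}, the process is strong Feller and regular.
\end{corollary}

An example is $P=-\nabla U$ with $U(u)=\sum_iu_i^4+\sum_{i<n}(u_i-u_{i+1})^4$ and noise in the first component only. Indeed, $P(e_i)$ is a nonzero multiple of $e_{i+1}$ modulo $e_1,\dots,e_i$. Theorem~\ref{t:main} also applies to this chain in $d=4$, for every small $\beta>0$.

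\subsubsection{The generalised KPZ equation}

\begin{corollary}\label{c:kpz}
Consider a geometric solution of
\[
\partial_tu=\partial_x^2u+\Gamma(u)(\partial_xu,\partial_xu)+B^0(u)+\sum_i\sigma_i(u)\xi_i .
\]
If the Lie algebra generated by the $\sigma_i$ spans $\R^n$ at every point, then the process is strong Feller and regular, for any $\Gamma$ and $B^0$.
\end{corollary}

The strong Feller property requires much less. It holds for \eqref{e:example} and for its extensions $\partial_tu_{i+1}=\partial_x^2u_{i+1}+(\partial_xu_i)^2$ of any length, since $\nabla_{e_i}e_i=e_{i+1}$.

\subsubsection{The Yang--Mills flow}

The Yang--Mills flow with DeTurck term \cite{CCHS} has nonlinearity
\[
F_\mu=\sum_\nu\,[A_\nu,2\partial_\nu A_\mu-\partial_\mu A_\nu+[A_\nu,A_\mu]] .
\]
With white noise in $d=2,3$ it is of type III. The $\mu$th bracket of $y\,dx^\mu$ and $z\,dx^\mu$ is $2[z,y]\,dx^\mu$. Theorem~\ref{t:main} therefore applies as soon as each $A_\mu$ is forced along a set of generators of the Lie algebra.

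\subsection{Outline}

We fix a realisation of the model and view \eqref{e:main} as a deterministic control system, the control being a smooth shift of the noise. Section~\ref{s:notation} collects what we need from the local solution theory.

In Section~\ref{s:shift} we show that, on a time interval of length $\delta$, the effect of any variation of the initial condition is close to a mixed derivative of bounded order with respect to the control. The error can be any power of $\delta$, and the cost is polynomial in $1/\delta$. Moreover, there are many such families of controls, and they do not interact with each other.

Section~\ref{s:abstract} lowers the order to one. To see how, let $y$ take values in $\R^n$ and suppose that a smooth field of covectors $\varphi$ annihilates the range of $Dy$ on an open set. Differentiating $\varphi\,Dy=0$ shows that $\varphi\,D^2y$ has rank at most $n$. If $D^2y(v_j,g_l)=\one_{j=l}W$ for more than $n$ pairs of directions, this forces $\varphi(W)=0$. A quantitative version survives in infinite dimensions, because parabolic smoothing makes the effective dimension at resolution $\mu$ grow more slowly than any power of $1/\mu$. It shows that the linearised system is approximately controllable at polynomial cost after a tiny random shift. Such a shift hardly changes the law of the noise.

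We can then halve the distance between two solutions on each of a sequence of time intervals of length about $k^{-2}$. The cost grows polynomially in $k$ while the distance decays geometrically, which gives continuity in total variation.

\section{Notations and assumptions}\label{s:notation}

\subsection{Conventions on notation}

We write $[m]=\{1,\dots,m\}$. The spaces $\CC^\gamma$ and $H^s$ on space-time are defined with the parabolic scaling, while $C^k$ has its usual meaning. Total variation distances take values in $[0,1]$. We fix a truncation $K$ of the heat kernel which vanishes for $t<0$, is radial in space and has small support, so that $\bar K=(\partial_t-\Delta)K-\delta_0$ is a test function.

In types I, II and III respectively, we set
\[
(r,\vartheta)=(2,1),\qquad(p,0),\qquad\bigl(q+1,\tfrac1{q+1}\bigr).
\]
Thus $r$ is the number of arguments of the bracket, $\vartheta\ge\alpha$, and
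\begin{equation}\label{e:marginal}
r(\vartheta+a)=2+a .
\end{equation}

\subsection{An enlarged equation}

A \emph{drift} is an expression $G=\sum_Vf_V(t,x)V(u)$, where $V$ runs over a basis of some fixed finite-dimensional space of smooth vector fields. These fields are constant in types II and III. Norms of $G$ are those of its coefficients $f_V$.

Given such fields $V_1,\dots,V_r$, smooth functions $c_i(t,x)$ and additional noises $\zeta_1,\dots,\zeta_r$, we consider
\begin{equation}\label{e:extI}
\partial_tu=\Delta u+F(u,\nabla u)+\sum_i\sigma_i(u)\xi_i+G+\sum_{i\le r}c_iV_i(u)\zeta_i
\end{equation}
in type I, and
\begin{equation}\label{e:extII}
\partial_tu=\Delta u+F(u+g,\nabla(u+g))+\sum_i\sigma_i\xi_i+G,\qquad g=\sum_{i\le r}c_iV_i\,K*\zeta_i ,
\end{equation}
in types II and III. We use the regularity structure associated with these equations in \cite{BHZ}, with degrees $|\xi_i|=\alpha-2-\kappa$ and $|\zeta_i|=\vartheta-2-3\kappa$ for a small $\kappa>0$. Noises and their symbols are denoted by the same letter, and $\CI,\CI_\mu$ represent $K,\partial_\mu K$. The elementary differential of a tree $\tau$ in the equation for $u$ is denoted by $\Upsilon[\tau]$, as in \cite{BCCH}.

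\begin{lemma}\label{l:count}
Let $\kappa$ be small and $\Upsilon[\tau]\ne0$.
\begin{enumerate}
\item[(i)] If $\Upsilon[\tau]$ involves $G$, then $|\tau|\ge0$.
\item[(ii)] If $|\tau|\le-2$, then $\tau$ contains no $\zeta_i$ and $\Upsilon[\tau]$ is constant. There is no such tree in type I.
\item[(iii)] If $|\tau|<0$ and $\tau$ contains all of $\zeta_1,\dots,\zeta_r$, then $\tau$ is one of
\[
\begin{aligned}
&\zeta_2\CI(\zeta_1),\quad\zeta_1\CI(\zeta_2),\quad\CI_\mu(\zeta_1)\CI_\nu(\zeta_2)&&\text{in type I},\\
&\textstyle\prod_i\CI(\zeta_i)&&\text{in type II},\\
&\textstyle\CI_\mu(\zeta_i)\prod_{j\ne i}\CI(\zeta_j)&&\text{in type III}.
\end{aligned}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a vertex with polynomial decoration of degree $k$ and with $j$ incoming kernel edges, of which $l$ carry a derivative. Define its excess to be $k$ if it carries a noise, and $k+2-l-(j-1)a$ otherwise. Induction on the tree gives
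\begin{equation}\label{e:count}
|\tau|+2+a=\sum_{\text{noises }\Xi\text{ in }\tau}(|\Xi|+2+a)+\sum_{\text{vertices}}\text{excess}.
\end{equation}
Each $\xi_i$ contributes $\alpha+a-\kappa$ and each $\zeta_i$ contributes $\vartheta+a-3\kappa$. By the form of $F$ and the definition of $a$, all excesses are nonnegative. Every nonzero term on the right of \eqref{e:count} is bounded below by a positive constant as $\kappa\to0$.

A vertex at which $G$ is used has excess at least $2+a$, which proves (i). In type I, the right side of \eqref{e:count} is positive, so $|\tau|>-2$. In the other types, a vertex with a nonconstant coefficient leaves a factor of some monomial unused, and so has excess at least $a$. Each $\zeta_i$ contributes at least $a-3\kappa$. In either case the total exceeds $a$, since a leaf contributes a positive amount and a vertex with a single incoming edge has positive excess. This proves (ii).

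In (iii), the $\zeta_i$ already contribute $2+a-3r\kappa$ by \eqref{e:marginal}. So there is no further noise and all excesses vanish. A vertex without noise and with zero excess has at least $r$ incoming edges, and each of them leads to a noise. This leaves only the listed trees.
\end{proof}

\subsection{Models and local solutions}

We use two general results. The first is the BPHZ theorem of Hairer and Steele \cite{HSt}.

\begin{theorem}\label{t:BPHZ}
Fix a subcritical rule for which all trees other than the noises have degree greater than $-(d+2)/2$. Let $\Xi=(\Xi_l)$ be a centred stationary noise. Suppose that it satisfies the spectral gap inequality $\operatorname{Var}f(\Xi)\le C\,\E\|Df(\Xi)\|^2$, where the norm is dual to that of $\bigoplus_lH^{s_l}$ and $|\Xi_l|<s_l-(d+2)/2$. Then the BPHZ lifts of the mollifications of $\Xi$ converge in probability. On compact sets, every moment of the norm of the limiting model is bounded in terms of $C$, uniformly in the law of $\Xi$.
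\end{theorem}

The condition on trees holds for our structure by \eqref{e:count}, since $\vartheta-2\ge\alpha-2\ge-(d+2)/2$. By \eqref{e:noise}, $\xi$ satisfies the spectral gap inequality with exponent $\beta$. The theorem is stated on the whole space. It applies to our periodic noises because the models are local and all kernels have small support.

The second result is the formula of \cite{BCCH} for the renormalised equation. For smooth noises, the solution built from the BPHZ model solves the classical equation with the additional term
\begin{equation}\label{e:counter}
\sum_{|\tau|<0}\frac{\ell(\tau)}{\operatorname{sym}(\tau)}\,\Upsilon[\tau],
\end{equation}
where $\ell$ is the BPHZ character and $\operatorname{sym}(\tau)$ is the symmetry factor.\footnote{Coefficients depending on $(t,x)$ are allowed. Trigonometric polynomials solve autonomous linear parabolic systems and can be added as components. The general case follows by continuity.} By Lemma~\ref{l:count}(i), the drift $G$ creates no counterterm.

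Let $\tilde U=\sum_{|\tau|\le-2}\Upsilon[\tau]\CI(\tau)/\operatorname{sym}(\tau)$. By Lemma~\ref{l:count}(ii) and \eqref{e:count}, its coefficients are constant and none of its planted subtrees has positive degree. It is therefore a modelled distribution. Its reconstruction is the process $S$ of the introduction, which depends only on $\xi$.

\begin{proposition}\label{p:local}
There is $\bar\eta\in(0,1)$ such that the following holds for $0<\gamma<\eta<\bar\eta$. For every $R$ there is $\delta_0>0$ such that, for models of norm at most $R$ and intervals $[s,t]\subset[0,1]$ of length $\delta\le\delta_0$, the equation for $v=u-S$ with $v(s)=x$ has a unique solution whenever
\[
\|x\|_{\CC^\eta}<R,\qquad\|G\|_{\CC^\gamma}<R,\qquad\|c\|_{C^3}<1 .
\]
The map $(x,G,c)\mapsto v\in\CC^\eta([s,t]\times\T^d)$ is smooth. It and each of its derivatives are bounded uniformly in $s$, $t$ and the model. The derivatives of $(x,G,c)\mapsto v(t)\in\CC^{\bar\eta}$ are uniformly $O(\delta^{-1})$. All these maps depend continuously on the model.
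\end{proposition}

\begin{proof}
We use the fixed point argument of \cite[Thm~7.8]{Hai}, after the generalised Da Prato--Debussche substitution $U=\tilde U+V$ of \cite[Sec.~5]{BCCH}. The trees of degree at most $-2$ cancel, and the truncation of $K$ adds a smooth forcing. For function-like $V\in\mathcal D^{2+\gamma,\eta}$, Lemma~\ref{l:count} shows that the remaining right side takes values in a sector of regularity greater than $\bar\eta-2$, if $\bar\eta$ is small. By the product rule \cite[Prop.~6.12]{Hai}, it belongs to $\mathcal D^{\gamma,\eta'}$ for some $\eta'>\eta-2$. In type I this uses $\alpha>0$ and $2\eta-2>\eta-2$. In the other types it uses $(p-1)\alpha>-2$ and $q\alpha>-1$.

The fixed point map is thus a contraction with constant $1/2$ on a fixed ball, for small $\delta$. Products and compositions with smooth functions are bounded on bounded sets and continuous in the model \cite{Hai,HP}. By Taylor's formula, the same is true of all derivatives of the fixed point map. The implicit function theorem gives the stated bounds in $\mathcal D^{2+\gamma,\eta}$. This norm controls both $\|v\|_{\CC^\eta}$ and $\delta^{(\bar\eta-\eta)/2}\|v(t)\|_{\CC^{\bar\eta}}$.
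\end{proof}

\section{A strong Feller theorem for control systems}\label{s:abstract}

This section is independent of the previous one, and the letters $n,p,q$ are reused.

\subsection{Statement}

Let $E\subset X$ be Banach spaces with $\|\cdot\|_X\le\|\cdot\|_E$. We assume that $E$ is a separable closed subspace of a real $L^p$ space, with $p$ an even integer. We also assume that, for some $\theta>0$ and every $M$, the inclusion $\iota\colon E\to X$ is within $CM^{-\theta}$ of an operator of rank at most $M$. Unless indicated otherwise, vectors are measured in $E$.

Controls are functions $h\in C^1([0,1]\times\T^d,\R^{n_0})$. We are given a partially defined flow $\Phi_{s,t}(x,h)$ on $X$, which depends on $h$ only through its restriction to $[s,t]$. We write $\delta=t-s$ and fix $q>0$.

\begin{assumption}\label{a:smooth}
For every $R$ there are $R'$ and $\delta_0>0$ such that, for $0<\delta\le\delta_0$, the map $\Phi_{s,t}$ is smooth from $\{\|x\|_X<R,\ \|h\|_{C^1}<1\}$ to $E$. On this set, $\|\Phi_{s,t}\|_X<R'$ and $\|D^j\Phi_{s,t}\|\le C_{j,R}\,\delta^{-q}$ for all $j\ge1$.
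\end{assumption}

\begin{definition}
Let $y$ be a smooth map with values in $E$. A family of directions $(h_{i,j})_{i\le m,\,j\le M}$ \emph{represents $W\in E$ at the point $b$ with accuracy $\eps$} if $M\ge1/\eps$ and
\begin{equation}\label{e:rep}
\Bigl\|D^{|I|}y(b)\bigl((h_{i,j_i})_{i\in I}\bigr)-\one_{\{I=[m],\ j_1=\dots=j_m\}}W\Bigr\|\le\eps
\end{equation}
for every nonempty $I\subset[m]$ and every $(j_i)\in[M]^I$. We call $m$ the \emph{order} of the family.
\end{definition}

\begin{assumption}\label{a:bracket}
For every $R$ there is $m$, and then for every $A$ there is $B$, such that the following holds for all small $\delta$. If $\|x\|_X<R$ and $\|w\|\le\delta^q$, then $D_x\Phi_{s,t}(x,0)w$ is a sum of at most $m$ vectors of norm at most $1$. Each of them is represented at $0$, for the map $\Phi_{s,t}(x,\cdot)$, with accuracy $\delta^A$ by a family of order at most $m$. The controls in these families are supported in $[s+\delta/4,s+\delta/2]$ and have $C^{d+3}$ norm at most $\delta^{-B}$.
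\end{assumption}

We next define a random control whose law does not depend on $\Phi$. Fix $T\in(0,1)$ and a large integer $N$. For $k\ge2$, let $t_k=T(1-1/k)$ and $\delta_k=t_{k+1}-t_k$, so that $\delta_k\asymp k^{-2}$. Let $\chi_k(t)$ be a rescaled smooth cutoff which equals $1$ on $t_k+\delta_k[\frac14,\frac12]$ and is supported in $t_k+\delta_k(0,\frac34)$. Let $(e_l)_{l\le D_k}$ be the real Fourier basis of the $\R^{n_0}$-valued trigonometric polynomials in $(t,x)$ of degree at most $k^N$. Set
\[
\Lambda_kb=\chi_k\sum_lb_le_l,\qquad Q_k=[-k^{-N^2},k^{-N^2}]^{D_k}.
\]
Let $\varrho_k$ be a probability density supported in $\frac12Q_k$, obtained as a product of rescaled copies of a fixed smooth bump. For fixed $N$, the quantities $D_k$, $\|\Lambda_k\|$ and $\|\nabla\varrho_k\|_{L^1}$ grow polynomially in $k$.

We denote by $\nu_{T,N}$ the law of $h=\sum_k\Lambda_kb_k$, where the $b_k$ are independent with densities $\varrho_k$. For $b\in Q_k$ one has
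\begin{equation}\label{e:tiny}
\|\Lambda_kb\|_{C^j}\le C_{j,T}\,k^{(N+2)(j+d+1)-N^2}.
\end{equation}
Hence the support of $\nu_{T,N}$ shrinks to $0$ in every $C^j$ as $N\to\infty$.

\begin{theorem}\label{t:abstract}
Let Assumptions~\ref{a:smooth} and~\ref{a:bracket} hold. Suppose that the trajectory started from $x_0$ at time $T/2$ with $h=0$ exists and is bounded in $X$ up to time $T$. Then, for all large $N$, the law of $\Phi_{T/2,T}(x,h)$ under $\nu_{T,N}$ is continuous in total variation at $x=x_0$.
\end{theorem}

\subsection{Reduction of the order}

In this subsection $Q\subset\R^D$ is a cube and $\varrho$ is a smooth probability density supported in its interior. The map $y\colon Q\to E$ is smooth and $\|W\|\le1$. We only use that $E$ is a closed subspace of an $L^p$ space.

Let $g_1,\dots,g_L\in\R^D$ and let $v_1,\dots,v_L$ be $C^1$ vector fields on $Q$. Define $J(b)\colon\R^L\to E$ and the errors $\mathsf e_j$ by
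\[
J(b)c=Dy(b)\sum_lc_lg_l,\qquad\mathsf e_j(b)=\max_l\|D^2y(b)(v_j(b),g_l)-\one_{j=l}W\| .
\]

\begin{lemma}\label{l:second}
Suppose that every $J(b)$ is within $s$ of an operator of rank at most $n$. For $\mu>0$, let $c(b)$ minimise $\frac1p\|W-J(b)c\|^p+\frac{\mu^2}2|c|^2$. Then $c$ is $C^1$, with
\begin{equation}\label{e:cbound}
|c|\le\mu^{-1},\qquad|\partial_vc|\le\mu^{-2}\|\partial_vJ\|\bigl(1+p\|J\|/\mu\bigr),
\end{equation}
and
\begin{equation}\label{e:second}
\int\|W-Jc\|^p\varrho\le\max_j\Bigl(\mu\|\operatorname{div}(\varrho v_j)\|_{L^1}+2p\sqrt L\int\mathsf e_j\varrho\Bigr)+p\sqrt{n/L}+p^2s/\mu .
\end{equation}
\end{lemma}

\begin{proof}
The function being minimised is smooth and uniformly convex in $c$, so $c$ is $C^1$ by the implicit function theorem. Let $z=W-Jc$. Comparison with $c=0$ gives $\|z\|\le1$ and $\mu|c|\le1$. Let $\varphi\in E^*$ and $H\colon E\to E^*$ be the first and second derivatives of $\frac1p\|\cdot\|^p$ at $z$. By H\"older's inequality, $\|\varphi\|\le1$ and $\|H\|\le p-1$. Moreover $H$ is symmetric and nonnegative. The Euler--Lagrange equation is $J^*\varphi=\mu^2c$, so
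\begin{equation}\label{e:phiW}
\varphi(W)=\|z\|^p+\mu^2|c|^2\ge\|z\|^p .
\end{equation}

Differentiate the Euler--Lagrange equation along $v$. With $J'=\partial_vJ$ and $\mathsf G=J^*HJ$, we find
\[
(\mu^2+\mathsf G)\,\partial_vc=J'^*\varphi-J^*HJ'c ,
\]
which gives \eqref{e:cbound}. Let $\Pi=\mathsf G(\mu^2+\mathsf G)^{-1}$, so that $0\le\Pi\le1$, and let $\mathbf e_j$ be the $j$th basis vector of $\R^L$. Then
\[
\mu^2\partial_vc_j=\varphi(J'\mathbf e_j)-\varphi(J'\Pi\mathbf e_j)-\langle HJ(1-\Pi)\mathbf e_j,J'c\rangle .
\]
We have $|\Pi\mathbf e_j|^2\le\Pi_{jj}$. Since $\mathsf G(1-\Pi)=\mu^2\Pi$, we also have
\[
\langle HJ(1-\Pi)\mathbf e_j,J(1-\Pi)\mathbf e_j\rangle=\mu^2\bigl(\Pi(1-\Pi)\bigr)_{jj}\le\mu^2\Pi_{jj}.
\]
The Cauchy--Schwarz inequality for $H$ and the bound $\mu|c|\le1$ now give
\[
|\mu^2\partial_vc_j-\varphi(J'\mathbf e_j)|\le p\,\|J'\|\,\Pi_{jj}^{1/2}.
\]

Take $v=v_j$. Then $\|J'\mathbf e_j-W\|\le\mathsf e_j$ and $\|J'\|\le1+\sqrt L\,\mathsf e_j$. By \eqref{e:phiW},
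\[
\|z\|^p\le\mu^2\partial_{v_j}c_j+2p\sqrt L\,\mathsf e_j+p\,\Pi_{jj}^{1/2}.
\]
We integrate against $\varrho$ and average over $j$. After an integration by parts, the first term is at most $\mu\|\operatorname{div}(\varrho v_j)\|_{L^1}$. The average of $\Pi_{jj}^{1/2}$ is at most $(\operatorname{tr}\Pi/L)^{1/2}$. Finally, $\mathsf G\le ps^2$ on a subspace of codimension at most $n$, so $\operatorname{tr}\Pi\le n+Lps^2/\mu^2$. This gives \eqref{e:second}.
\end{proof}

In the next statement it is essential that $A$ does not depend on the cost $B$, and that the rank in (b) does not depend on $B'$.

\begin{proposition}\label{p:reduce}
For every $m$ there is $A=A(m,p)$, and for every $B$ there is $B'=B'(m,p,B)$, such that the following holds for $\eps\le\eps_0(m,p,B)$. Assume that:
\begin{enumerate}
\item[(a)] $D$, $\|\nabla\varrho\|_{L^1}$ and the derivatives of $y$ of orders $1,\dots,m+1$ are bounded by $\eps^{-B}$;
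\item[(b)] for $b\in Q$, $1\le j\le m$ and unit vectors $w_i$, the operator $D^jy(b)(w_1,\dots,w_{j-1},\cdot)$ is within $\eps^{B'}$ of an operator of rank at most $1/\eps$;
\item[(c)] a single family $(h_{i,j})$ of order $m$, with $|h_{i,j}|\le\eps^{-B}$, represents $W$ with accuracy $\eps^A$ at every point of $Q$.
\end{enumerate}
Then there is a vector field $v$ on $Q$ with $\|v\|_{C^1}\le\eps^{-B'}$ and $\int\|W-Dy\,v\|\varrho\le\eps$.
\end{proposition}

\begin{proof}
We argue by induction on $m$. For $m=1$, take $A=1$ and $v=h_{1,1}$. For $m>1$, let $\tilde A=A(m-1,p)$ and set
\[
\tilde\eps=\eps^{2p+5},\qquad L=\lceil\eps^{-2p-3}\rceil,\qquad M=\lceil\tilde\eps^{-\tilde A}\rceil,\qquad A=(2p+5)(2\tilde A+1).
\]
For small $\eps$ we have $(L+1)M\le\tilde\eps^{-\tilde A-1}\le\eps^{-A}$. We can therefore choose $L$ disjoint blocks of $M$ indices $j$ each. Let $g_l$ be the sum of the $h_{1,j}$ over the $l$th block, and consider
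\[
\tilde y=(y,\,Dy\,g_1,\dots,Dy\,g_L)\colon Q\to E^{L+1}.
\]
With the $\ell^p$ norm, $E^{L+1}$ is again a closed subspace of an $L^p$ space. Let $\tilde W_l$ have entry $W$ in the position of $Dy\,g_l$, and $0$ elsewhere.

We check the hypotheses for $\tilde y$, $\tilde W_l$ and $\tilde\eps$ at order $m-1$. Take the directions $h_{i,j}$ with $2\le i\le m$ and $j$ in the $l$th block. By \eqref{e:rep}, they represent $\tilde W_l$ with error at most $(L+1)M\eps^A\le\tilde\eps^{\tilde A}$, which is (c). Hypothesis (a) holds with $\tilde B=B+\tilde A+1$. Let $\tilde B'=B'(m-1,p,\tilde B)$. The operators in (b) for $\tilde y$ are within $(L+1)M\eps^{B'-B}$ of operators of rank at most $(L+1)/\eps\le1/\tilde\eps$. So (b) holds if $B'$ is large.

The induction hypothesis now gives vector fields $v_l$ with $\|v_l\|_{C^1}\le\tilde\eps^{-\tilde B'}$ and $\int\|\tilde W_l-D\tilde y\,v_l\|\varrho\le\tilde\eps$. In the notation of Lemma~\ref{l:second},
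\[
\int\mathsf e_l\varrho\le\tilde\eps,\qquad\|\operatorname{div}(\varrho v_l)\|_{L^1}\le2\eps^{-B}\tilde\eps^{-\tilde B'}.
\]
Apply that lemma with $\mu=\eps^{p+1+B}\tilde\eps^{\tilde B'}$ and $n=1/\eps$. By (b) we may take $s=\sqrt LM\eps^{B'-B}$, which is at most $\mu\eps^{p+1}$ if $B'$ is large. Every term on the right of \eqref{e:second} is then $O(\eps^{p+1})$. By Jensen's inequality, $v=\sum_lc_lg_l$ satisfies $\int\|W-Dy\,v\|\varrho\le\eps$. By \eqref{e:cbound}, its $C^1$ norm is bounded by a power of $1/\eps$ depending only on $m,p,B$. Enlarging $B'$ once more completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:abstract}}

By Assumption~\ref{a:smooth} and \eqref{e:tiny}, there is $R$ with the following property for all large $N$. Every trajectory started near $x_0$, with a control $\sum_k\Lambda_kb_k$ where $b_k\in Q_k$, exists up to time $T$ and has $X$-norm less than $R-1$. Call $x$ \emph{$k$-reachable} if it is the value at time $t_k$ of such a trajectory started from $x_0$.

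Let $m$ be given by Assumption~\ref{a:bracket}. Fix $c\ge q+2$ with $c\theta/2\ge qm+1$. For a $k$-reachable $x$, write
\[
\delta=\delta_k,\qquad\eps=\delta^c,\qquad\Phi=\Phi_{t_k,t_{k+1}},\qquad y(b)=\Phi(x,\Lambda_kb).
\]
All estimates below hold for large $k$, uniformly in $x$.

\smallskip\noindent\textbf{Step 1: hypotheses (a) and (c).}
Let $A$ be as in Proposition~\ref{p:reduce}, maximised over orders up to $m$. Apply Assumption~\ref{a:bracket} with accuracy $\delta\eps^A$, and call the resulting exponent $B_0$. Replace each control $h_{i,j}$ by the vector $\hat h_{i,j}\in\R^{D_k}$ of its Fourier coefficients. Since $\chi_kh_{i,j}=h_{i,j}$, we have
\[
|\hat h_{i,j}|\lesssim\delta^{-B_0},\qquad\|\Lambda_k\hat h_{i,j}-h_{i,j}\|_{C^1}\lesssim k^{2-N}\delta^{-B_0}.
\]
Also $\|\Lambda_kb\|_{C^1}\le k^{-N}$ on $Q_k$. By Assumption~\ref{a:smooth}, the derivatives of $y$ at $b$ along the $\hat h_{i,j}$ differ from those of $\Phi(x,\cdot)$ at $0$ along the $h_{i,j}$ by $O(k^{2-N}\delta^{-q-mB_0})$. This is less than $\eps^A/2$ for all large $N$, and we fix such an $N$. Then (a) and (c) hold for some $B$, which in turn determines $B'$.

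\smallskip\noindent\textbf{Step 2: hypothesis (b).}
The control vanishes on the last quarter of $[t_k,t_{k+1}]$. Divide this quarter into $n$ equal parts, so that $y$ is a composition of $n+1$ maps. By the chain rule, $D^jy(b)(w_1,\dots,w_{j-1},\cdot)$ is a sum of at most $C_n$ operators of the form
\[
T_n\,\iota\,T_{n-1}\,\iota\cdots\iota\,T_0 .
\]
Here $T_i$ is a derivative of the $i$th map with all but one of its arguments frozen, and it takes values in $E$. Each of the $n+1$ maps contributes at most $m$ derivative factors to such a term, so
\[
\prod_i\|T_i\|\le C_n\delta^{-qm(n+1)}(1+\|\Lambda_k\|)^m.
\]
Subtract from each $\iota$ its approximation of rank $M=\lceil\eps^{-1/2}\rceil$. This changes the sum by an operator of rank at most $C_nM\le1/\eps$. Since $M^{-\theta}\le\delta^{qm+1}$, what remains has norm at most $C_n\delta^{n-qm}(1+\|\Lambda_k\|)^m$. For a large fixed $n$, this is at most $\eps^{B'}$.

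\smallskip\noindent\textbf{Step 3: halving the distance.}
Let $\|w\|\le2^{-k}$. Apply Proposition~\ref{p:reduce} to each summand of $D_x\Phi(x,0)(\delta^qw/\|w\|)$, then add and rescale. This gives a vector field $v$ on $Q_k$ with
\begin{equation}\label{e:v}
\|v\|_{C^1}\le\delta^{-C}\|w\|,\qquad\int\|D_x\Phi(x,0)w-Dy\,v\|\varrho_k\le m\delta^2\|w\| .
\end{equation}
Let $\Theta(b)=b-v(b)$ and $y'(b)=\Phi(x+w,\Lambda_kb)$. Since $v$ is exponentially small in $k$, the map $\Theta$ is a diffeomorphism from $Q_k$ onto its image. This image contains $\frac12Q_k$, and $\Theta(\frac12Q_k)\subset Q_k$. The polynomial bounds on $D_k$ and $\|\nabla\varrho_k\|_{L^1}$ give
\begin{equation}\label{e:TV}
\int|(\varrho_k\circ\Theta)\det D\Theta-\varrho_k|\le\delta^{-C}2^{-k}.
\end{equation}
By Taylor's formula,
\[
y'(\Theta(b))-y(b)=D_x\Phi(x,0)w-Dy(b)v(b)+O\bigl(\delta^{-q}k^{-N}\|w\|+\delta^{-C}\|w\|^2\bigr).
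\]
By \eqref{e:v} and Markov's inequality, we conclude that
\begin{equation}\label{e:half}
\|y'(\Theta(b))-y(b)\|\le\|w\|/2
\end{equation}
outside a set of $\varrho_k$-measure at most $4m\delta^2$.

\smallskip\noindent\textbf{Step 4: iteration.}
Let $\Psi\colon X\to[0,1]$ be Lipschitz and put $\Psi_k(x)=\int\Psi(\Phi_{t_k,T}(x,h))\,\nu_{T,N}(dh)$. Define
\[
\omega_k=\sup\bigl\{|\Psi_k(x+w)-\Psi_k(x)|:\ x\text{ is }k\text{-reachable},\ \|w\|\le2^{-k}\bigr\}.
\]
By independence, $\Psi_k(x)=\int\Psi_{k+1}(y(b))\varrho_k(b)\,db$, and the same holds for $x+w$ with $y'$ in place of $y$. The points $y(b)$ are $(k+1)$-reachable. So \eqref{e:TV} and \eqref{e:half} give
\[
\omega_k\le\omega_{k+1}+4m\delta_k^2+\delta_k^{-C}2^{-k}\le\omega_{k+1}+\delta_k
\]
for $k\ge k_0$, where $k_0$ does not depend on $\Psi$. Assumption~\ref{a:smooth} also gives $\omega_k\lesssim\operatorname{Lip}(\Psi)(T-t_k)^{-q}2^{-k}$, which tends to $0$. Summing, we obtain $\omega_k\le T/k$ for $k\ge k_0$.

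Fix $k\ge k_0$. If $x$ is close enough to $x_0$, then $\|\Phi_{T/2,t_k}(x,h)-\Phi_{T/2,t_k}(x_0,h)\|\le2^{-k}$ for all $h$ in the support of $\nu_{T,N}$. The integrals of $\Psi$ against the two laws at time $T$ then differ by at most $T/k$. This holds for every Lipschitz $\Psi$ with values in $[0,1]$, so their total variation distance is at most $T/k$. \qed

\section{The construction of the shifts}\label{s:shift}

We return to \eqref{e:main} and verify Assumption~\ref{a:bracket} for almost every realisation of $\xi$.

\subsection{Auxiliary noises}

Let $\rho\ge0$ be a nonzero smooth function on space-time, radial in space and supported in the unit ball. Let $\mathsf w_1,\dots,\mathsf w_{r-1}$ be white noises, independent of each other and of $\xi$. Set
\[
\omega_i=\sin(\rho*\mathsf w_i)\quad(i<r),\qquad\omega_r=\omega_1\cdots\omega_{r-1}.
\]
These fields are bounded and have finite range of dependence. Their joint law is invariant under changing the signs of any two of them. The covariance $\mathsf c$ of $\omega_1$ is a positive multiple of $\sinh(\rho*\rho(-\,\cdot))$, so it is nonnegative, and
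\begin{equation}\label{e:corr}
\E\prod_{i\le r}\omega_i(z_i)=\prod_{i<r}\mathsf c(z_i-z_r).
\end{equation}
Given test functions $\rho_i$ and a small dyadic $\lambda$, we define
\[
\zeta_i^\lambda(t,x)=\lambda^{\vartheta-2}(\rho_i*\omega_i)(t/\lambda^2,x/\lambda),
\]
where the $\mathsf w_i$ are taken to have spatial period $1/\lambda$. Let $\boldsymbol\Pi$ be the canonical lift of $\zeta^\lambda$. With $c_i\equiv1$, we set
\[
\mathfrak b^\lambda(V_1,\dots,V_r)=\sum_\tau\E(\boldsymbol\Pi\tau)(0)\,\Upsilon[\tau],
\]
where the sum runs over the trees of Lemma~\ref{l:count}(iii).

\begin{lemma}\label{l:brackets}
There are finitely many choices of $(\rho_i)$ with the following property. For each of them $\mathfrak b^\lambda=\mathfrak b+O(\lambda)$, coefficient by coefficient, and the brackets \eqref{e:brackets} are linear combinations of the resulting operations $\mathfrak b$.
\end{lemma}

\begin{proof}
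Write $\zeta_i=\zeta_i^\lambda$ and $g_i=K*\zeta_i$.

In type I, take $\rho_1=\rho$ and $\rho_2=C\rho(t-5,x)$, so that $\zeta_2$ is a delayed multiple of $\zeta_1$. The delay exceeds the correlation time, so $\E\zeta_1g_2=0$. The quantity $\E\zeta_2g_1$ is positive and independent of small $\lambda$, and we choose $C$ to make it $1$. By stationarity,
\[
0=\E(\partial_t-\Delta)(g_1g_2)=1-2\,\E\,\nabla g_1\cdot\nabla g_2+O(\lambda^d).
\]
The error comes from $\bar K$, and is bounded by the $L^1$ norm of the covariance of $\zeta$. By isotropy, $\E\,\partial_\mu g_1\partial_\nu g_2=\one_{\mu=\nu}/(2d)+O(\lambda)$. The relevant elementary differentials are $DV_2\,V_1$ and $2\Gamma^{\mu\nu}(V_1,V_2)$, so $\mathfrak b=\nabla_{V_1}V_2$.

In types II and III, fix $x_1,\dots,x_r\in\R^d$ and take $\rho_i=(\partial_t-\Delta)\rho(t,x+x_i)$. Then $g_i=\bar g_i+\bar K*\bar g_i$, where
\[
\bar g_i(t,x)=\lambda^\vartheta(\rho*\omega_i)(t/\lambda^2,x/\lambda+x_i).
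\]
Since $\omega_i$ is centred with finite range of dependence, $\bar K*\bar g_i$ and its gradient are $O(\lambda^{\vartheta+1})$ in $L^2$ of the probability space. They are also $O(\lambda^\vartheta)$ uniformly. Let
\[
\mathsf M(x_1,\dots,x_r)=\E\prod_i(\rho*\omega_i)(0,x_i).
\]
In type II we obtain $\mathfrak b=\mathsf M\,D^pP(V_1,\dots,V_p)$, and $\mathsf M(0)>0$ by \eqref{e:corr}. In type III, where $r\vartheta=1$, we obtain
\[
\mathfrak b=\sum_{i,\mu}\frac{\partial\mathsf M}{\partial x_i^\mu}\,D^qQ^\mu\bigl((V_j)_{j\ne i}\bigr)V_i .
\]
By \eqref{e:corr}, $\mathsf M$ is nonzero, invariant under simultaneous translations, and compactly supported modulo these. It is therefore invariant under no other translation. So its gradients span $\{(y_i):\sum_iy_i=0\}$, which yields the brackets in \eqref{e:brackets}.
\end{proof}

For each choice of $(\rho_i)$ and each $\lambda$, let $\zeta^{\lambda,j}$, $j\le1/\lambda$, be independent copies of $\zeta^\lambda$. For $\mathbf j=(j_1,\dots,j_r)$, write $\zeta^{\lambda,\mathbf j}=(\zeta_i^{\lambda,j_i})_{i\le r}$.

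\begin{lemma}\label{l:models}
Almost surely, the BPHZ models of $(\xi,\lambda^{-\kappa}\zeta^{\lambda,\mathbf j})$ are bounded on compact sets, uniformly in $\lambda$ and $\mathbf j$.
\end{lemma}

\begin{proof}
Shifting the $\mathsf w_i$ by $h\in L^2$ changes each $\omega_i$ by $O(\|h\|_{L^2})$ in $L^2$. By scaling, it changes $\lambda^{-2\kappa}\zeta_i^\lambda$ by $O(\|h\|_{L^2})$ in $H^s$, where $s=\vartheta-2+(d+2)/2-2\kappa$. In type I this exponent is positive. In the other types $d\ge2$, so $s\ge-2\kappa$, and for negative $s$ we use that $\rho_i$ is the image of a test function under $\partial_t-\Delta$.

By the Gaussian Poincar\'e inequality, $(\xi,\lambda^{-2\kappa}\zeta^{\lambda,\mathbf j})$ satisfies the hypothesis of Theorem~\ref{t:BPHZ} with a uniform constant. There are $\lambda^{-r}$ values of $\mathbf j$. By the Borel--Cantelli lemma, all these models have norm at most $C\lambda^{-\kappa}$, for an almost surely finite $C$.

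Now multiply the auxiliary noises by $\lambda^\kappa$. This multiplies $\Pi_z\tau$ by a factor of at most $\lambda^\kappa$ if $\tau$ contains some $\zeta_i$. On the other trees, $\Pi$ is the model of $\xi$. So $\Pi$ is uniformly bounded, and for admissible models this also bounds $\Gamma$ \cite[Thm~5.14]{Hai}.
\end{proof}

\subsection{Counterterms as mixed derivatives}

Fix a realisation of all the noises for which Lemma~\ref{l:models} holds, and for which the countably many mollified models converge along a subsequence. By Fubini's theorem, this is possible for almost every $\xi$.

Let $X=\CC^\eta(\T^d,\R^n)$. Let $E$ be the Sobolev--Slobodeckij space $W^{\eta_0,p_0}$, where $p_0$ is even and $\eta<\eta_0-d/p_0<\eta_0<\bar\eta$. It is a closed subspace of an $L^{p_0}$ space, and $\CC^{\bar\eta}\subset E\subset\CC^{\eta_0-d/p_0}$. Smooth Fourier cutoffs approximate the inclusion $E\to X$ at a polynomial rate. After rescaling the norm of $E$, we are in the setting of Section~\ref{s:abstract}.

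Fix $R$, a short interval $[s,t]$ and $\|x\|_X<R$. Let $Y(G)$ be the remainder at time $t$ for the equation with drift $G$ and $c=0$. Let $f_1,\dots,f_r$ be smooth and supported in $(s,t)\times\T^d$, and put $f=f_1\cdots f_r$. Define the drifts
\begin{equation}\label{e:H}
H_i=
\begin{cases}
f_i\,\zeta_i^{\lambda,j_i}\,V_i&\text{in type I},\\
(\partial_t-\Delta)\bigl(f_i\,K*\zeta_i^{\lambda,j_i}\bigr)V_i&\text{in types II and III}.
\end{cases}
\end{equation}

\begin{proposition}\label{p:pair}
Let $k\ge0$, let $\mathbf G=(G_1,\dots,G_k)$ be drifts, and let $J\subset[r]$ be nonempty. Write $V=\mathfrak b(V_1,\dots,V_r)$. Then
\begin{multline*}
\Bigl\|D^{k+|J|}Y(0)\bigl(\mathbf G,(H_i)_{i\in J}\bigr)-\one_{\{J=[r],\ j_1=\dots=j_r\}}D^{k+1}Y(0)(\mathbf G,fV)\Bigr\|_E\\
\le C\delta^{-1}\lambda^\kappa\prod_{l\le k}\|G_l\|_{\CC^\gamma}\prod_{i\le r}(1+\|f_i\|_{C^3}),
\end{multline*}
where $C$ does not depend on $s$, $t$, $x$, $\lambda$ or $\mathbf j$.
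\end{proposition}

\begin{proof}
Let $\hat Y(G,c)$ be the remainder at time $t$ for \eqref{e:extI} or \eqref{e:extII}, driven by the model of Lemma~\ref{l:models}. Then $\hat Y(G,0)=Y(G)$. We claim that, as Taylor series in $b\in\R^r$,
\begin{equation}\label{e:key}
Y\Bigl(G+\sum_ib_iH_i\Bigr)\equiv\hat Y\Bigl(G+\one_{\{j_1=\dots=j_r\}}\,b_1\cdots b_r\,f\,\mathfrak b^\lambda,\ (\lambda^\kappa b_if_i)_i\Bigr)\pmod{b_1^2,\dots,b_r^2}.
\end{equation}
By Proposition~\ref{p:local}, it is enough to prove this with all noises mollified. Both sides then come from classical equations. On the left, in types II and III, we substitute $u=u'+g$ with $g=\sum_ib_if_iV_i\,K*\zeta_i^{\lambda,j_i}$. This does not change the values at times $s$ and $t$. The left side is then the solution of the enlarged equation with only those counterterms in \eqref{e:counter} whose trees contain no $\zeta_i$.

Consider a tree which does contain some $\zeta_i$. If it contains one of them twice, its counterterm is divisible by $b_i^2$. Otherwise, unless it contains all of them and $j_1=\dots=j_r$, there is a copy $\zeta^{\lambda,j}$ from which it uses a nonempty proper subset of the components. Change the signs of one used and one unused component of this copy. This preserves the law of the noise and changes the sign of $\ell(\tau)$, so $\ell(\tau)=0$.

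The remaining trees are those of Lemma~\ref{l:count}(iii). Their symmetry factors are $1$. By the same sign argument, their proper subtrees need no renormalisation, so $\ell(\tau)$ is minus the expectation of their canonical lift. Their total contribution is therefore $-b_1\cdots b_r\,f\,\mathfrak b^\lambda$, which cancels the extra drift on the right of \eqref{e:key}. The two equations thus agree modulo $b_1^2,\dots,b_r^2$. The derivatives of their solutions in distinct $b_i$ at $b=0$ solve the same triangular linear system, which proves \eqref{e:key}.

Now apply $\prod_{i\in J}\partial_{b_i}$ to \eqref{e:key} and differentiate along $\mathbf G$, at $b=0$ and $G=0$. On the right we obtain the main term of the statement with $\mathfrak b^\lambda$ in place of $\mathfrak b$, plus $\lambda^{\kappa|J|}$ times a derivative of $\hat Y$ along $\mathbf G$ and $(f_i)_{i\in J}$. The bound follows from Proposition~\ref{p:local} and Lemmas~\ref{l:brackets} and~\ref{l:models}.
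\end{proof}

\subsection{A recursive construction}

Let $\Phi_{s,t}(x,h)=Y(\sum_ih_i\sigma_i)$. This flow satisfies Assumption~\ref{a:smooth} by Proposition~\ref{p:local}.

\begin{proposition}\label{p:verify}
Under Assumption~\ref{a:H}, the flow $\Phi$ satisfies Assumption~\ref{a:bracket}, with the exponent $q$ there equal to $4$.
\end{proposition}

\begin{proof}
For $\|x\|_X<R$ and small $\delta$, the remainder takes values in a fixed ball of $\R^n$. By Assumption~\ref{a:H}, Lemma~\ref{l:brackets} and compactness, there are finitely many fields $U_l$, each obtained from the $\sigma_i$ by iterating the operations $\mathfrak b$, which span $\R^n$ on a neighbourhood of this ball. Choose smooth covector fields $\phi_l$ with $\sum_lU_l\,\phi_l=\mathrm{Id}$ there. In types II and III they can be taken constant.

Let $\|w\|_E\le\delta^4$, and let $\bar w$ be the derivative of the uncontrolled solution with respect to $x$ in the direction $w$. Let $\chi(t)$ be a rescaled smooth function which increases from $0$ to $1$ on $[s+\delta/3,s+2\delta/5]$. For mollified noise, $\chi\bar w$ solves the linearised equation with zero initial condition and source $\chi'\bar w$. Passing to the limit gives
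\[
D_x\Phi_{s,t}(x,0)w=\sum_lW_l,\qquad W_l=DY(0)(\psi_lU_l),\qquad\psi_l=\chi'\,\phi_l(u)\bar w .
\]
We have $\|\psi_l\|_{\CC^\eta}\lesssim\delta^{-2}\|w\|_E$. Hence $\|W_l\|_E\le1$ for small $\delta$.

Fix $l$. Call a list of fields $(Z_1,\dots,Z_m)$ \emph{good} if, for every $A$ and all small $\delta$, the vector $W_l$ is represented at $0$, for the map $Y$, with accuracy $\delta^A$ by drifts $G_{i,j}=f_{i,j}Z_i$. We require each $C^k$ norm of the $f_{i,j}$ to be bounded by a power of $1/\delta$, uniformly in $s,t,x,w$. We also require their supports to lie in $s+\delta I$, for a fixed compact interval $I\subset(\frac14,\frac12)$.

The list $(U_l)$ is good. Indeed, we can take every $f_{1,j}$ to be the mollification of $\psi_l$ at a scale which is a large power of $\delta$, and use $\gamma<\eta$.

Suppose that $(Z_1,\dots,Z_m)$ is good and that $Z_m=\mathfrak b(V_1,\dots,V_r)$. We claim that the list $(Z_1,\dots,Z_{m-1},V_1,\dots,V_r)$ is good. Start from a family with accuracy $\delta^{A+1}$, and keep $\lceil\delta^{-A}\rceil$ of its indices $j$. For each $j$, replace $G_{m,j}$ by the $r$ drifts \eqref{e:H} built from the copy $\zeta^{\lambda,j}$. Here $f_1=f_{m,j}$, and $f_2=\dots=f_r$ is a cutoff in time which equals $1$ on $s+\delta I$ and has slightly larger support.

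Take $\lambda$ comparable to a sufficiently large power of $\delta$. Mixed derivatives which involve none of the new drifts are unchanged, and they are small by \eqref{e:rep}. By Proposition~\ref{p:pair}, those which involve a new drift are at most $\delta^{A+1}$, unless they involve all $r$ of them with the same index $j$. In that case they are within $\delta^{A+1}$ of the corresponding derivative along $G_{m,j}$. So \eqref{e:rep} holds with accuracy $\delta^A$. The new coefficients have polynomially bounded norms because the $\omega_i$ are bounded. This proves the claim.

Goodness does not depend on the order of the list. After finitely many steps we therefore reach a good list which consists only of fields $\sigma_i$. Its length does not depend on $A$ or $\delta$. This is Assumption~\ref{a:bracket}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

Let $x_k\to x$ and fix $T<\min\{t,1\}$. Let $h$ have law $\nu_{T,N}$ and be independent of $\xi$. By the lower bound in \eqref{e:noise}, the Cameron--Martin norm of $h$ is controlled by one of its $C^j$ norms. So, by \eqref{e:tiny}, the total variation distance $\eps_N$ between the laws of $\xi$ and $\xi+h$ tends to $0$ as $N\to\infty$.

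The solution driven by $\xi+h$ coincides almost surely with the solution driven by $\xi$ with the drift $\sum_ih_i\sigma_i$. For mollified noise this follows from Lemma~\ref{l:count}(i). It passes to the limit by Proposition~\ref{p:local}, since the laws of $\xi$ and $\xi+h$ are equivalent for each fixed $h$.

The two descriptions also have the same initial condition and explosion time. Indeed, $S(\xi+h)-S(\xi)$ vanishes before time $T/2$ and is H\"older continuous. To see the latter, use the shift operator on models \cite{HM18,HS} to write this difference as a sum of terms $K*\boldsymbol\Pi\tau$ in which at least one noise is replaced by $h$. By the counting in Lemma~\ref{l:count}(ii), these $\tau$ lie in a sector of regularity greater than $\bar\eta-2$.

Since $h$ vanishes after time $T$, the solution after time $t$ is a fixed measurable function of $\xi$ and $\Phi_{0,T}(x,h)$. Let $d_{k,N}(\xi)$ be the total variation distance between the laws of $\Phi_{0,T}(x_k,h)$ and $\Phi_{0,T}(x,h)$, with $\xi$ fixed. Then
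\[
\|\mathbf P^t_{x_k}-\mathbf P^t_x\|_{\mathrm{TV}}\le2\eps_N+\E\,d_{k,N}(\xi).
\]
On the event $T_*>T$, the remainders at time $T/2$ converge as $k\to\infty$. By Proposition~\ref{p:verify} and Theorem~\ref{t:abstract}, almost surely on this event we have $\limsup_kd_{k,N}=0$ for all large $N$. Apply Fatou's lemma, first in $k$ and then in $N$, to get
\[
\limsup_k\|\mathbf P^t_{x_k}-\mathbf P^t_x\|_{\mathrm{TV}}\le\mathbf P(T_*\le T).
\]
Letting $T\to0$ proves the theorem.

The initial condition was used only through the continuity of the remainder at time $T/2$. For the $P(\Phi)_2$ and $\Phi^4_3$ systems, this continuity also holds for initial data $u(0)$ in the usual spaces of negative regularity \cite{DD}, \cite[Sec.~9.4]{Hai}. So the corresponding Markov processes are strong Feller. \qed

\appendix

\section{Applications}

\subsection{Proof of Theorem~\ref{t:sharp}}

Suppose that Assumption~\ref{a:H} fails at a point $u_0$. In case (a) we take $u_0=0$ and $\mathcal N=\CV$. Then $S$ takes values in $\mathcal N$, and all counterterms are tangent to $\mathcal N$. So the solution started from $u_0$ stays in $\mathcal N$.

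In case (b), $\CV$ is a Lie algebra of analytic vector fields. By Nagano's theorem \cite{Nag}, there is a proper local submanifold $\mathcal N$ through $u_0$ whose tangent spaces are spanned by $\CV$. It is totally geodesic because $\CV$ is closed under $\nabla$. A geometric solution is a limit of classical solutions whose counterterms are iterated covariant derivatives of the $\sigma_i$ \cite{BGHZ}, and these belong to $\CV$. The classical equations therefore restrict to $\mathcal N$. Hence the solution started from the constant $u_0$ stays in $\mathcal N$ until it leaves a fixed neighbourhood $O$ of $u_0$.

In both cases, choose a smooth function $\pi$ which vanishes on $\mathcal N\cap O$ and a vector $e$ with $D\pi(u_0)e=1$. In case (a) we take $O=\R^n$ and $\pi$ linear, so that $\pi(u)=\pi(v)$. Let $v^\eps$ be the remainder started from $u_0+\eps e$. By Proposition~\ref{p:local}, the derivative of $\pi(v^\eps(t,0))$ at $\eps=0$ tends to $1$ almost surely as $t\to0$. So, for small $t$, with probability at least $3/4$ this derivative is nonzero and $\pi(v^0(t,0))=0$. The event $\pi(v^\eps(t,0))\ne0$ then has probability at most $1/4$ for $\eps=0$, and at least $2/3$ for small $\eps\ne0$. Thus $\mathbf P^t_x$ is not continuous at $u_0$. The converse is Theorem~\ref{t:main}. \qed

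\subsection{Proof of Corollaries~\ref{c:phi} and~\ref{c:kpz}}\label{s:ergodic}

Write $P_t(x,\cdot)$ for the transition probabilities restricted to the state space. They are strong Feller by Theorem~\ref{t:main}, and it is enough to show that they have full support. Indeed, if $P_t(x,A)>0$ and $0<s<t$, then $P_s(\cdot,A)$ is positive on a nonempty open set. Hence $P_{t'}(x',A)>0$ for all $x'$ and all $t'>s$, which proves equivalence.

An invariant probability measure then has full support. The continuous function $P_t1$ equals $1$ almost everywhere for this measure, and so everywhere. Uniqueness and convergence in total variation follow from Doob's theorem \cite{KS}.

\smallskip\noindent\textbf{The generalised KPZ equation.}
Let $\mathcal A_1=\{\sigma_i\}$ and $\mathcal A_{k+1}=\{\nabla_{\sigma_i}V,\nabla_V\sigma_i:V\in\mathcal A_k\}$. By \cite[Thm~1.15 and App.~C.3]{HS}, there is a smooth field $\tilde B$ such that the support contains all solutions of
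\[
\partial_tu=\partial_x^2u+\Gamma(u)(\partial_xu,\partial_xu)+\tilde B(u)+\sum_Vf_VV(u).
\]
Here the sum runs over any finite subset of $\bigcup_k\mathcal A_k$, and the $f_V$ are arbitrary smooth functions. The span of the $\mathcal A_k$ contains the Lie algebra generated by the $\sigma_i$. So every smooth path solves this equation for suitable $f_V$. Running the equation without control for a short time makes the state smooth, after which we can steer it to any smooth function at time $t$.

\smallskip\noindent\textbf{Systems of $\Phi^4_3$ equations.}
The trees are those of the scalar equation with labelled edges, so \cite[Thm~1.7 and App.~C.1]{HS} applies. It shows that the support contains all solutions of
\[
\partial_tu=\Delta u+\tilde P(u)+\psi
\]
with $\psi$ smooth and valued in the span of the $\sigma_i$, for some $\tilde P$ such that $\tilde P-P$ is affine. We conclude by the usual saturation argument \cite{AS,GHM}.

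Suppose that the endpoints at time $t$ lie in the support for all controls $\psi$ with compact support in $(0,t)$ and values in a subspace $\mathcal E$. Let $e\in\mathcal E$, and let $f$ be smooth with compact support in $(0,t)\times\T^3$. Let $\chi$ be smooth and periodic, with $\int\chi=0$ and $\int\chi^3=1$. Add $(\partial_t-\Delta)g$ to the control, where $g=f\chi(kx_1)e$. As $k\to\infty$, the function $u-g$ converges to the solution with the additional term
\[
\tfrac12f^2\Bigl(\int\chi^2\Bigr)D^2\tilde P(u)(e,e)+\tfrac16f^3D^3P(e,e,e).
\]
We can make $\int\chi^2$ arbitrarily small, and cubes of smooth functions are uniformly dense. So $D^3P(e,e,e)$ can be added to $\mathcal E$. By polarisation and Assumption~\ref{a:H}, we reach $\mathcal E=\R^n$ after finitely many steps. We can then steer to any smooth function as before. \qed

\end{document}
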